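\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\mG}{\mathcal G}
\newcommand{\mI}{\mathcal I}
\newcommand{\mM}{\mathcal M}
\newcommand{\mV}{\mathcal V}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\one}{\mathbf 1}

\title[Locally compact nilpotent systems]{Host--Kra factors for groups of finite rank and locally compact nilpotent systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
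Let $G$ be a countable abelian group. We determine when the Host--Kra factors of $G$-actions can be described by locally compact nilpotent groups. Suppose that $G$ has finite rank, that is, $\dim_\Q G\otimes\Q<\infty$. Then every ergodic $G$-system of order $<k+1$ is a factor of an inverse limit of homogeneous spaces of finite dimensional, locally compact, $k$-step nilpotent groups, on which any prescribed torsion-free cover of $G$ acts (Theorem \ref{main}). This applies to $\Q^d$ and to all torsion groups. For every group of infinite rank the statement fails at order $<4$, whatever the cover and the nilpotency class (Theorem \ref{counter}). We also prove, for all countable abelian groups, Shalom's conjecture on measurable families of cocycles of finite type (Theorem \ref{countable}).
\end{abstract}
\maketitle

\section{Introduction}

The theorem of Host and Kra \cite{HK} and Ziegler \cite{Z} identifies the factors which govern the multiple ergodic averages of a $\Z$-action: they are inverse limits of homogeneous spaces of nilpotent Lie groups. When the acting group is not finitely generated, Lie groups no longer suffice. The closest substitutes are the locally compact nilpotent groups. They have Haar measures, their near-actions are genuine actions, and their compactly generated open subgroups are inverse limits of Lie groups. In this paper we find all countable abelian groups for which the theorem holds, up to extensions, with these substitutes.\\

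\textbf{Conventions:} The letters $G$ and $H$ denote countable abelian groups. A $G$-system is a standard probability space $(X,\mu)$ with a measure preserving action $(T_g)_{g\in G}$. Factors are identified with invariant $\sigma$-algebras, and functions on a factor with their lifts. We write $\T=\R/\Z$ additively. For $s\in\T$ we let $\|s\|$ be the distance from $s$ to $0$, and $e(s)=e^{2\pi is}$. The group $\mM(X)$ of measurable maps $X\to\T$ is divisible, and it is Polish under convergence in measure. We put $\Delta_g\phi=\phi\circ T_g-\phi$. The group $P_{<m}(X)$ of \emph{phase polynomials of degree $<m$} consists of the $\phi\in\mM(X)$ with $\Delta_{g_1}\cdots\Delta_{g_m}\phi=0$ for all $g_1,\dots,g_m$. Topological groups are Hausdorff and second countable. The \emph{rank} of an abelian group $A$ is $\dim_\Q A\otimes\Q$.

\begin{defn}[Cubic measures and Host--Kra factors]
Let $X^{[m]}=X^{\{0,1\}^m}$ with the diagonal action, and let $\mu^{[0]}=\mu$. Given $\mu^{[m]}$, let $\mI^{[m]}$ be the $\sigma$-algebra of invariant sets of $(X^{[m]},\mu^{[m]})$, and let $\mu^{[m+1]}$ be the relatively independent square of $\mu^{[m]}$ over $\mI^{[m]}$. For ergodic $X$ and $m\ge1$, the factor $Z_{<m}(X)$ consists of the sets $B$ for which $1_B(x_{\mathbf 0})$ agrees $\mu^{[m]}$-almost everywhere with a function of the other $2^m-1$ coordinates. If $X=Z_{<m}(X)$, then $X$ is \emph{of order $<m$}.
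\end{defn}

Equivalently, $Z_{<m}(X)$ is the characteristic factor of the $m$-th Gowers--Host--Kra seminorm. The standard facts that we use about these objects are listed in Appendix \ref{background}, and those about topological groups in Appendix \ref{groups}.

The first structure theorem for an infinitely generated group was that of Bergelson, Tao and Ziegler \cite{BTZ} for $\mathbb F_p^\omega$. Shalom \cite{Sh} treated $\bigoplus_{p\in P}\Z/p\Z$ for an arbitrary multiset $P$ of primes. After extending both the system and the acting group, he obtained inverse limits of homogeneous spaces of finite dimensional nilpotent Polish groups, and he observed that these groups need not be locally compact. Jamneshan, Shalom and Tao \cite{JST2,JST3} obtained homogeneous extensions for groups of bounded exponent. For systems of order $<3$ they proved a result for every $G$ \cite{JST1}: these systems are inverse limits of quotients of locally compact $2$-step nilpotent groups by lattices. See also the earlier work \cite{Sh2}.

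A second line of work uses the nilspaces of Antol\'in Camarena and Szegedy \cite{ACS}. Candela and Szegedy \cite{CS} showed that every ergodic system of finite order is a nilspace system. Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGS} showed that minimal $\Z^\omega$-systems of finite order are factors of inverse limits of orbit closures of polynomial sequences in nilmanifolds. They have since proved the inverse theorem for the Gowers norms on all finite abelian groups \cite{CGS2}. These results do not provide a transitive nilpotent group. Ackelsberg, Jamneshan and Shalom \cite{AJS}, who proved that minimal systems of finite order are uniquely ergodic, list a Host--Kra structure theorem for general $G$ as an open problem.

\section{Main results}

\subsection{Covers and locally compact nilpotent systems}
As in \cite{Sh}, we allow the acting group to be extended.

\begin{defn}[Covers]
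A \emph{cover} of $G$ is a countable abelian group $H$ with a homomorphism onto $G$. Every $G$-system is then also an $H$-system, with the same cubic measures and the same Host--Kra factors.
\end{defn}

The free abelian group $\Z^\omega$ is a torsion-free cover of every $G$. Often there are much smaller ones. A torsion-free group covers itself, and $\Q/\Z$ and its subgroups are covered by subgroups of $\Q$.

\begin{defn}[Locally compact nilpotent systems]
A \emph{locally compact $k$-step nilpotent $H$-system} is a compact space $L/\Lambda$ with an $L$-invariant probability measure, where $L$ is a locally compact $k$-step nilpotent group, $\Lambda$ is a closed subgroup, and $H$ acts through a homomorphism $H\to L$. We call $L$ \emph{finite dimensional} if it has a finite series of closed normal subgroups in which each quotient is a Lie group or is totally disconnected.
\end{defn}

\subsection{The structure theorem}

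\begin{thm}[Structure theorem]\label{main}
Let $G$ be a countable abelian group of finite rank, let $H$ be a torsion-free cover of $G$, and let $k\geq1$. Every ergodic $G$-system of order $<k+1$ is, as an $H$-system, a factor of an inverse limit of ergodic locally compact $k$-step nilpotent $H$-systems $L_n/\Lambda_n$. Moreover, each $L_n$ is finite dimensional and each $\Lambda_n$ is totally disconnected.
\end{thm}

Every torsion group has rank zero. Thus the theorem applies to the groups of \cite{BTZ,Sh,JST2,JST3}, and also to $\Q/\Z$ and $\bigoplus_n\Z/p^n\Z$. For subgroups of $\Q^d$ one can take $H=G$. No further group can be added to the list.

\begin{thm}[Groups of infinite rank]\label{counter}
Let $G$ be a countable abelian group of infinite rank. There are an ergodic $G$-system $X$ of order $<4$ and a function $f$ on $X$ with $|f|=1$ such that the following holds. For every cover $H$ of $G$, every locally compact nilpotent $H$-system $Y$ of any step, and every joining of $X$ and $Y$, we have $\E(f|Y)=0$.
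\end{thm}

By martingale convergence, this $X$ is not a factor of an inverse limit of locally compact nilpotent systems. We obtain the following characterization.

\begin{cor}\label{classification}
Let $G$ be a countable abelian group and let $k\geq3$. The following are equivalent.
\begin{enumerate}[(i)]
\item $G$ has finite rank.
\item Every ergodic $G$-system of order $<k+1$ is a factor of an inverse limit of locally compact $k$-step nilpotent $H$-systems, for some cover $H$ of $G$.
\end{enumerate}
\end{cor}

For $k\le2$, statement (ii) holds for every $G$ by \cite{JST1}. So the question is now answered for all $G$ and all $k$.

\begin{rem}
We do not prove that $\Lambda_n$ can be chosen discrete. Also, for $\bigoplus_{p\in P}\Z/p\Z$ the theorem in \cite{Sh} uses the torsion cover $\bigoplus_{p\in P}\Z/p^m\Z$ with $m=O_k(1)$. Theorem \ref{main} gains local compactness in that case, but does not recover this cover.
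\end{rem}

\subsection{Cocycles of finite type}
Let $Z^1_{<m}(G,X,\T)$ be the group of cocycles of type $<m$ (Appendix \ref{background}). It contains the group $B^1(G,X,\T)$ of coboundaries, and the group $PC_{<m}(G,X,\T)$ of cocycles $\rho$ with $\rho_g\in P_{<m}(X)$ for all $g$.

\begin{thm}[Countable index]\label{countable}
Let $G$ be any countable abelian group, let $X$ be an ergodic $G$-system and let $m\geq1$. Then $PC_{<m}(G,X,\T)+B^1(G,X,\T)$ has at most countable index in $Z^1_{<m}(G,X,\T)$. Consequently, every measurable map from a probability space to $Z^1_{<m}(G,X,\T)$ takes values in a single coset of this subgroup on a set of positive measure.
\end{thm}

The second assertion is the conjecture of Shalom \cite[Conjecture 2.15]{Sh}. It was known for $\Z$ \cite[Lemma 9.2]{HK} and for $\bigoplus_{p\in P}\Z/p\Z$ \cite[Theorem 3.1]{Sh}.

\subsection{The main steps in the proof of Theorem \ref{main}}
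The plan follows the three steps of \cite{Sh}, but each of them is carried out differently.

\textbf{Step 1} (Section \ref{cubes}). The obstruction to lifting a transformation from one Host--Kra factor to the next is a function on cubes, which we call a cube cocycle. We show that small cube cocycles are trivial. This gives Theorem \ref{countable}. It also replaces the induction along the lower central series in \cite{HK,Sh}.

\textbf{Step 2} (Section \ref{inverse}). A relative form of Step 1 reduces the problem to systems whose structure groups are finite dimensional. The rank of $G$ is used only here.

\textbf{Step 3} (Sections \ref{extension}--\ref{partII}). We show that finite valued cube cocycles become trivial on an extension of the same dimension. This produces enough lifts, but they form a group which need not be locally compact. We then find a locally compact group inside it, by a construction that resembles a restricted product.

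Theorem \ref{counter} is proved in Section \ref{infinite}, independently of these steps.

\section{Cube cocycles and the countable index theorem}\label{cubes}

In this section $X$ is a $G$-system, and it is not assumed to be ergodic unless we say so. We write a point of $X^{[m]}$ as a pair of points of $X^{[m-1]}$, by cutting the cube across its last axis. For $\phi\in\mM(X)$ let
$$d^{[m]}\phi(\bx)=\sum_{\omega\in\{0,1\}^m}(-1)^{m-|\omega|}\phi(x_\omega).$$
Let $\nu^{[m]}$ be the relatively independent joining of three copies of $\mu^{[m-1]}$ over $\mI^{[m-1]}$. The following is an almost everywhere version of the nilspace cocycles of \cite{ACS}.

\begin{defn}[Cube cocycles]
For $m\geq1$, an \emph{$m$-cube cocycle} is a function $c\in\mM(X^{[m]})$ which is invariant under permutations of the $m$ axes and satisfies
\begin{equation}\label{concat}
c(\bx,\by)+c(\by,\bz)=c(\bx,\bz)\qquad\nu^{[m]}\text{-almost everywhere.}
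\end{equation}
A $0$-cube cocycle is an arbitrary element of $\mM(X)$.
\end{defn}

Exchanging $\bx$ and $\by$ in \eqref{concat} shows that $c$ changes sign under reflection in any axis. Every $d^{[m]}\phi$ is a cube cocycle, and so is the lift of a cube cocycle to an extension. We denote by $\mG(X)$ the Host--Kra group of $X$ (Appendix \ref{background}).

\begin{lem}[Derivatives]\label{derivative}
Let $m\geq1$, let $c$ be an $m$-cube cocycle and let $t\in\mG(X)$. Then
$$D_tc(\by):=c(\bx,t^{[m-1]}\by)-c(\bx,\by)$$
does not depend on $\bx$, and it is an $(m-1)$-cube cocycle. The operators $D_g=D_{T_g}$ have the following properties.
\begin{enumerate}[(i)]
\item $D_{g+h}c=D_gc+(D_hc)\circ T_g^{[m-1]}$ and $D_gd^{[m]}\phi=d^{[m-1]}\Delta_g\phi$.
\item If $m\geq2$, then $D_gD_hc=D_hD_gc$.
\item If $D_{g_1}\cdots D_{g_m}c=0$ for all $g_1,\dots,g_m$, then $c=0$.
\end{enumerate}
In particular, $d^{[m]}\phi=0$ if and only if $\phi\in P_{<m}(X)$.
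\end{lem}

\begin{proof}
Let $t_{(i)}$ be the map of $X^{[m]}$ which applies $t$ at the vertices with $\omega_i=1$. The map $t^{[m-1]}$ preserves almost every ergodic component of $\mu^{[m-1]}$. Hence $t_{(m)}$ preserves $\mu^{[m]}$, and \eqref{concat} also holds with $t^{[m-1]}\bz$ in place of $\bz$. Subtracting the two identities, we see that $c\circ t_{(m)}-c$ has the same value at $(\bx,\bz)$ and at $(\by,\bz)$. So it is a function $D_tc$ of $\bz$ alone. It is symmetric in the first $m-1$ axes.

Let $m\geq2$, and cut the cube across the axis $m-1$ instead. Then $t_{(m)}=s\times s$ for a measure preserving map $s$ of $X^{[m-1]}$. As $s\times s$ preserves $\mu^{[m]}$, the map $s$ commutes with $\E(\cdot|\mI^{[m-1]})$, so $s\times s\times s$ preserves $\nu^{[m]}$. Therefore $c\circ t_{(m)}-c$ satisfies \eqref{concat} across this axis. Restriction of the three cubes to the vertices with $\omega_m=1$ maps $\nu^{[m]}$ to $\nu^{[m-1]}$, by Proposition \ref{cubic}. This proves \eqref{concat} for $D_tc$.

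Part (i) follows from the definition. As a function on $X^{[m]}$, $D_gD_hc$ is obtained by differencing $c$ along the commuting maps $(T_h)_{(m)}$ and $(T_g)_{(m-1)}$. It depends only on the vertices with $\omega_{m-1}=\omega_m=1$. Transposing the last two axes gives (ii). If $D_gc=0$ for all $g$, then $c(\bx,\by)$ is a function of $\bx$ alone, by the ergodicity of the components, and \eqref{concat} forces $c=0$. Now (iii) follows by induction on $m$.
\end{proof}

\begin{lem}\label{typecube}
Let $X$ be ergodic, and let $\rho$ be a $\T$-valued cocycle with $d^{[m]}\rho_g=\Delta_gF$ for all $g$. Then $c_\rho(\bx,\by):=F(\by)-F(\bx)$ is an $(m+1)$-cube cocycle. It depends only on $\rho$, it is additive in $\rho$, and $D_tc_\rho=F\circ t^{[m]}-F$. If $\rho=\Delta\phi$ on an extension of $X$, then $c_\rho=d^{[m+1]}\phi$ on that extension.
\end{lem}

\begin{proof}
An invariant function on $X^{[m]}$ takes the same value at $\bx$ and at $\by$. Since $F$ is unique up to such a function, $c_\rho$ is well defined and additive. If $\rho=\Delta\phi$, then $F-d^{[m]}\phi$ is invariant, which gives the last claim. Such an extension exists, namely $X\times_\rho\T$, so $c_\rho$ is symmetric. The remaining claims are immediate.
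\end{proof}

\subsection{Small cube cocycles are trivial}
The next proof combines the averaging over subdivided cubes from \cite{ACS} with the self-correction familiar from low degree testing \cite{AKKLR}.

\begin{prop}[Rigidity]\label{rigid}
Let $m\geq1$ and $0<\varepsilon<12^{-m}$. Let $c$ be an $m$-cube cocycle with $\int\|c\|\,d\lambda^{[m]}\leq\varepsilon$ for almost every ergodic component $\lambda$ of $\mu$. Then $c=d^{[m]}\phi$ for some $\phi\in\mM(X)$ with $\int\|\phi\|\,d\lambda\leq7^m\varepsilon$ for almost every $\lambda$.
\end{prop}

\begin{proof}
Let $\kappa_x^\omega$ denote the measure $\mu^{[m]}$ conditioned on $x_\omega=x$.

\textbf{Claim:} There are random cubes $\bx$ and $\by^\omega$, $\omega\in\{0,1\}^m$, such that $\bx$ has law $\mu^{[m]}$, the law of $\by^\omega$ given $\bx$ is $\kappa^\omega_{x_\omega}$, and every $m$-cube cocycle $c'$ satisfies
\begin{equation}\label{split}
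c'(\bx)=\sum_\omega c'(\by^\omega)\qquad\text{almost surely.}
\end{equation}

To \emph{split} a cube across the axis $i$, let $\mathbf a,\mathbf b$ be its faces $\omega_i=0,1$, sample $\bz$ from their common ergodic component, and form the children $(\mathbf a,\bz)$ and $(\bz,\mathbf b)$, labelled $0$ and $1$. If the cube has law $\mu^{[m]}$, then so do its children, and the values of $c'$ on them add up to its value on the cube. Split $\bx$ across the first axis, then both children across the second axis, and so on. Let $\by^\omega$ be the descendant with labels $\omega_1,\dots,\omega_m$. This gives \eqref{split}.

The transition operator from a cube to its child $a$ is the conditional expectation $\Pi_{i,a}$ on the face $\omega_i=a$. Thus
$$\E(f(\by^\omega)|\bx)=\Pi_{1,\omega_1}\cdots\Pi_{m,\omega_m}f(\bx).$$
We have $\Pi_{i,0}(f'\otimes f'')=(f'\cdot\E(f''|\mI^{[m-1]}))\otimes1$, and similarly for $\Pi_{i,1}$. By Proposition \ref{cubic}(ii), $\Pi_{i,a}$ therefore maps functions of a face in which $\omega_i$ is free to functions of the half $\omega_i=a$ of that face. So the displayed expression depends only on $x_\omega$. All the faces involved contain the vertex $\omega$, so the expression equals $\E(f|x_\omega)$. This proves the claim.

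Let $\one=(1,\dots,1)$, and let $\tau_x$ be the law of $c$ under $\kappa_x^\one$. By the reflection rule, $\tau_x$ is also the law of $(-1)^{m-|\omega|}c$ under $\kappa_x^\omega$. Condition on $x_\one=x$, and let $\lambda$ be the ergodic component of $x$. Then $c(\bx)$ and $c(\by^\one)$ are independent with law $\tau_x$. For $\omega\neq\one$ the point $x_\omega$ has law $\lambda$, so $\by^\omega$ has law $\lambda^{[m]}$. Hence \eqref{split} gives
$$\iint\|s-s'\|\,d\tau_x(s)\,d\tau_x(s')\leq2^m\varepsilon\qquad\text{for almost every }x.$$
Choose $\phi_0(x)$ measurably with $\int\|s-\phi_0(x)\|\,d\tau_x(s)\leq2^m\varepsilon$. Then $\int\|\phi_0\|\,d\lambda\leq(2^m+1)\varepsilon$. Using \eqref{split} again, now conditionally on $\bx$, we find that $c'=c-d^{[m]}\phi_0$ satisfies $\|c'\|\leq4^m\varepsilon$ almost everywhere.

Let $\tilde c$ be the real lift of $c'$ with $|\tilde c|\leq4^m\varepsilon$. Since $(2^m+1)4^m\varepsilon<1$, both \eqref{split} and the reflection rule hold for $\tilde c$ in $\R$. Taking the expectation of \eqref{split} given $\bx$, we get $\tilde c=d^{[m]}\phi_1$ with $\phi_1(x)=\int\tilde c\,d\kappa^\one_x$. Put $\phi=\phi_0+\phi_1$.
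\end{proof}

Let $C_r$ denote the subgroup of $\T$ of order $r$.

\begin{cor}\label{cohomology}
Let $X$ be ergodic, let $m\geq1$, and let $A$ be $\T$ or $C_r$. Modulo the functions $d^{[m]}\phi$ with $\phi:X\to A$, there are at most countably many $A$-valued $m$-cube cocycles.
\end{cor}

\begin{proof}
For $A=\T$ we are dividing a separable group by a subgroup which is open, by Proposition \ref{rigid}. For $A=C_r$ it is then enough to count the classes of the $C_r$-valued functions $d^{[m]}\phi$ with $\phi\in\mM(X)$. Here $r\phi\in P_{<m}(X)$, and the class is determined by $r\phi$ modulo constants. By Lemma \ref{separation} there are countably many possibilities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{countable}]
By Lemma \ref{typecube} and Corollary \ref{cohomology}, the cocycles $\rho$ with $c_\rho=d^{[m+1]}\phi$ for some $\phi\in\mM(X)$ form a subgroup of at most countable index. Applying $D_g$ to this equation gives $d^{[m]}(\rho_g-\Delta_g\phi)=0$. Hence $\rho-\Delta\phi\in PC_{<m}(G,X,\T)$, which proves the first assertion. The cosets of $PC_{<m}+B^1$ are continuous images of a Polish space, so they are universally measurable. As there are countably many of them, the second assertion follows.
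\end{proof}

\section{Approximation by finite dimensional systems}\label{inverse}

Let $X$ be ergodic. By Proposition \ref{factors} we can write $Z_{<j+1}(X)=Z_{<j}(X)\times_{\rho_j}U_j$ for every $j\geq1$. Let $\mV_j(X)$ be the group of $\phi\in\mM(Z_{<j+1}(X))$ with $\Delta_g\phi\in\mM(Z_{<j}(X))$ for all $g$. The derivatives of such a $\phi$ along $U_j$ are invariant, hence constant. Thus $\phi(z,u)=\chi(u)+\psi(z)$ for a unique character $\chi:U_j\to\T$, and
$$A_j(X):=\mV_j(X)/\mM(Z_{<j}(X))\cong\widehat U_j.$$
If $W$ is a factor of $X$, then $A_j(W)$ is a subgroup of $A_j(X)$, by Proposition \ref{factors}(i).

\begin{defn}[Dimension]
An ergodic system $X$ of finite order is \emph{finite dimensional} if every $A_j(X)$ has finite rank. An extension $X\to W$ of ergodic systems is \emph{zero dimensional} if every $A_j(X)/A_j(W)$ is a torsion group.
\end{defn}

This section is devoted to the following generalization of \cite[Theorem 4.3]{Sh}, without the bound on exponents given there.

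\begin{thm}\label{approx}
If $G$ has finite rank, then every ergodic $G$-system of order $<k+1$ is the inverse limit of an increasing sequence of finite dimensional factors.
\end{thm}

\subsection{Structure groups of extensions}

\begin{lem}\label{ranks}
Let $X$ be ergodic and let $j\geq1$.
\begin{enumerate}[(i)]
\item If $X$ is the inverse limit of the factors $X_n$, then $A_j(X)=\bigcup_nA_j(X_n)$.
\item If $X=W\times_\sigma K$ with $K$ compact abelian, then $A_j(X)/A_j(W)$ embeds in a quotient of $\widehat K$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\phi\in\mV_j(X)$ put $\mathcal L_\phi=e(\phi)L^2(Z_{<j}(X))$. Different classes in $A_j(X)$ give orthogonal spaces. Let $W$ be any factor. By Proposition \ref{factors}, the projection of $L^2(W)$ to $L^2(Z_{<j+1}(X))$ lies in the closed span of the spaces $\mathcal L_{\phi'}$ with $\phi'\in\mV_j(W)$. So the class of $\phi$ belongs to $A_j(W)$ whenever $\mathcal L_\phi$ is not orthogonal to $L^2(W)$. This proves (i).

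In (ii), the group $K$ acts on $X$ by automorphisms. Let $K'$ be the closed subgroup which acts trivially on $Z_{<j}(X)$. For $\phi\in\mV_j(X)$ and $a\in K$, the function $\phi\circ a-\phi$ is $Z_{<j}(X)$-measurable, by Proposition \ref{HKgroup}. If $a\in K'$, it is also invariant, hence constant. We get a homomorphism $A_j(X)\to\widehat{K'}$ which vanishes on $A_j(W)$. We show that its kernel is no larger.

Let $\Xi\subseteq\widehat K$ be the set of characters which have a nonzero eigenfunction in $L^2(Z_{<j}(X))$. Patching together the $G$-translates of an eigenfunction and normalizing, we can make it unimodular. Hence $\Xi$ is a group. Its annihilator is $K'$, so $\Xi=(K')^\perp$.

Now suppose that $\phi$ is $K'$-invariant. Take a nonzero Fourier component of $e(\phi)$ with respect to $K$. It lies in $\mathcal L_\phi$, and its frequency lies in $\Xi$. Dividing it by a unimodular $Z_{<j}(X)$-measurable eigenfunction of the same frequency gives a nonzero element of $\mathcal L_\phi\cap L^2(W)$. So the class of $\phi$ is in $A_j(W)$.
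\end{proof}

In particular, zero dimensional extensions are closed under inverse limits as well as under composition.

\begin{lem}\label{abelian}
Let $W$ be a factor of an ergodic system $X$. Let $B\leq\mM(X)$ be a countable group with $\Delta_gb\in\mM(W)$ for all $b\in B$ and $g\in G$. Then $W$ and $B$ generate an extension of $W$ by the compact group dual to $B/(B\cap\mM(W))$.
\end{lem}

\begin{proof}
As $\mM(W)$ is divisible, the identity map of $B\cap\mM(W)$ extends to a homomorphism $p:B\to\mM(W)$. Replacing each $b$ by $b-p(b)$, we may assume that $B\cap\mM(W)=0$. For $b\in B$ the function $e(b)\overline{\E(e(b)|W)}$ is invariant, hence constant. If this constant is not zero, then $b$ is $W$-measurable. Thus $\E(e(b)|W)=0$ for $b\neq0$. This says that the map $x\mapsto(b(x))_{b\in B}\in\widehat B$ is Haar distributed and independent of $W$. Its derivatives are $W$-measurable, so the lemma follows.
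\end{proof}

\begin{cor}\label{tower}
Let $X$ be ergodic.
\begin{enumerate}[(i)]
\item The join of two finite dimensional factors of $X$ of order $<k+1$ is finite dimensional and of order $<k+1$.
\item Suppose that $X$ is generated by a factor $W$ and the translates of a function $\phi\in\mM(X)$, all of whose $m$-fold derivatives are $W$-measurable. If $G$ has finite rank, then so does every $A_j(X)/A_j(W)$. If $r\phi=0$ for some $r\geq1$, then $X\to W$ is zero dimensional.
\end{enumerate}
\end{cor}

\begin{proof}
Let $X',X''$ be the factors in (i). Both lie in $Z_{<k+1}(X)$. By Lemma \ref{abelian}, $X'\vee Z_{<j+1}(X'')$ is an extension of $X'\vee Z_{<j}(X'')$ by a group whose dual is a quotient of $A_j(X'')$. Apply Lemma \ref{ranks}(ii) $k$ times.

For (ii), let $W_i$ be the factor generated by $W$ and the derivatives of $\phi$ of order at least $i$. Then $W_m=W$ and $W_0=X$. Modulo $\mM(W_{i+1})$, the function $\Delta_{g_1}\cdots\Delta_{g_i}\phi$ is additive in each of $g_1,\dots,g_i$. By Lemma \ref{abelian}, $W_i$ is an extension of $W_{i+1}$ by a group whose dual is a quotient of $G^{\otimes i}$. This dual is annihilated by $r$ if $r\phi=0$. Apply Lemma \ref{ranks}(ii) again.
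\end{proof}

\subsection{Descent to a factor}

\begin{lem}[Descent]\label{descent}
For every $m\geq1$ there is $\varepsilon_m>0$ with the following property. Let $W$ be a factor of an ergodic system $X$. Let $c$ be an $m$-cube cocycle on $X$ with $\int\|c-\tilde c\|\,d\mu^{[m]}\leq\varepsilon_m$ for some $\tilde c\in\mM(W^{[m]})$. Then there is $\phi\in\mM(X)$ such that $D_{g_1}\cdots D_{g_m}(c-d^{[m]}\phi)$ is $W$-measurable for all $g_1,\dots,g_m$.
\end{lem}

\begin{proof}
Take $\varepsilon=\varepsilon_m$ with $2\varepsilon<12^{-m}$ and $6\cdot7^m\varepsilon<\min(\delta_m,1/4)$, where $\delta_m$ is as in Lemma \ref{separation}. Let $X_l$ be the relatively independent joining of $l$ copies of $X$ over $W$, and let $p_1,p_2:X_2\to X$ be the projections. Almost every ergodic component of $X_2$ is a self-joining of $X$ over $W$. On each such component, the cube cocycle $c\circ p_1-c\circ p_2$ has mean norm at most $2\varepsilon$. By Proposition \ref{rigid},
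\begin{equation}\label{difference}
c\circ p_1-c\circ p_2=d^{[m]}\psi,
\end{equation}
where $\psi\in\mM(X_2)$ has mean norm at most $2\cdot7^m\varepsilon$ on almost every component. On $X_3$ consider
$$P(x,x',x'')=\psi(x,x')+\psi(x',x'')-\psi(x,x'').$$
By \eqref{difference}, $d^{[m]}P=0$. By Lemma \ref{separation}, $P$ is constant on almost every ergodic component, and then $\|P\|<1/4$. Its real lift $\tilde P$ with $|\tilde P|<1/4$ is invariant, and on $X_4$ it satisfies
$$\tilde P(x,x',x'')=\tilde P(x_0,x,x')+\tilde P(x_0,x',x'')-\tilde P(x_0,x,x'').$$
Let $b(x,x')$ be the average of $\tilde P(x_0,x,x')$ over $x_0$. This function is invariant, so replacing $\psi$ by $\psi-b$ does not affect \eqref{difference}. After this replacement $P=0$.

Sample $x''$ as a measurable function of its image in $W$ and of an independent uniform parameter, and fix a typical value of the parameter. The identity $P=0$ becomes $\psi(x,x')=\phi(x)-\phi(x')$ for some $\phi\in\mM(X)$. Now apply $D_{g_1}\cdots D_{g_m}$ to \eqref{difference}. The function in the statement has the same value at $x$ and at $x'$ almost everywhere on $X_2$, so it is $W$-measurable.
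\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
We use induction on $k$, the case $k=0$ being trivial. Write $X=Z\times_\rho U$ with $Z=Z_{<k}(X)$, and let $W_n$ be finite dimensional factors increasing to $Z$. Fix $\chi\in\widehat U$, and put $\phi_\chi(z,u)=\chi(u)$. By Lemma \ref{typecube}, $d^{[k+1]}\phi_\chi=c_{\chi\circ\rho}$ is a cube cocycle on $Z$. For large $n$ it is close in measure to a function on $W_n^{[k+1]}$. By Lemma \ref{descent} there is $\psi\in\mM(Z)$ such that the $(k+1)$-fold derivatives of $\phi_\chi-\psi$ are $W_n$-measurable.

By Corollary \ref{tower}(ii), the factor generated by $W_n$ and $\phi_\chi-\psi$ is finite dimensional. These countably many factors, together with the $W_n$, generate $X$. Their finite joins are finite dimensional by Corollary \ref{tower}(i).
\end{proof}

\section{Removing torsion obstructions by extensions}\label{extension}

From here to the end of Section \ref{partII}, the acting group $H$ is torsion-free. The next result uses the idea of integrating symmetric multi-cocycles on an extension, as in \cite[Section 5]{Sh} and \cite{JST2}. Compare also the lifting of polynomial maps in \cite{CGS}.

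\begin{prop}\label{kill}
Let $m\geq1$ and let $X$ be an ergodic $H$-system of order $<m$. There is an ergodic zero dimensional extension $Y$ of $X$, of order $<m$, such that for every $r$, every $C_r$-valued $m$-cube cocycle on $X$ equals $d^{[m]}\phi$ for some $\phi:Y\to C_r$.
\end{prop}

\begin{proof}
By Corollary \ref{cohomology} only countably many cocycles have to be treated. We may treat them one at a time and pass to the inverse limit. So fix one $C_r$-valued cocycle $c$, and put $q_{h_1,\dots,h_m}=D_{h_1}\cdots D_{h_m}c$. By Lemma \ref{derivative}, this function on $X$ is symmetric in $h_1,\dots,h_m$, and it is a cocycle in each of them. Let $\mathcal P_x$ be the compact set of maps $\Phi:H\to C_r$ such that
\begin{equation}\label{integrate}
\partial_{h_1}\cdots\partial_{h_m}\Phi(h)=q_{h_1,\dots,h_m}(T_hx)\qquad\text{for all }h,h_1,\dots,h_m\in H,
\end{equation}
where $\partial_{h'}\Phi(h)=\Phi(h+h')-\Phi(h)$.

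We claim that $\mathcal P_x\neq\emptyset$ for almost every $x$. By compactness it is enough to solve \eqref{integrate} on a finitely generated subgroup. Such a subgroup is free, say with basis $e_1,\dots,e_d$. For a multiset $I=\{i_1,\dots,i_m\}$ put $\Phi_I(h)=q_{e_{i_1},\dots,e_{i_m}}(T_hx)$. The cocycle identity gives
$$\partial_{e_i}\Phi_{J+j}=\partial_{e_j}\Phi_{J+i}\qquad\text{whenever }|J|=m-1.$$
Summing along lattice paths, we obtain functions $\Phi_J$ with $\partial_{e_i}\Phi_J=\Phi_{J+i}$ for all $i$. They satisfy the same relations with $m-1$ in place of $m$. After $m$ steps we reach a function $\Phi=\Phi_\emptyset$ for which \eqref{integrate} holds when $h_1,\dots,h_m$ are basis vectors. Both sides of \eqref{integrate} are cocycles in each $h_i$, so the claim follows.

Consider the probability measures on $X\times C_r^H$ which project to $\mu$ and are concentrated on $\{(x,\Phi):\Phi\in\mathcal P_x\}$. They form a convex set, which is nonempty by measurable selection. It is compact for the topology given by integration against products of a function in $L^\infty(X)$ and a continuous function of $\Phi$. The group $H$ acts on it, by $T_h$ on $X$ and by the shift on $C_r^H$. By the Markov--Kakutani theorem there is an invariant measure. Let $Y$ be a typical ergodic component of it, and let $\phi(x,\Phi)=\Phi(0)$.

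By \eqref{integrate} and Lemma \ref{derivative}(iii), $c=d^{[m]}\phi$ on $Y$. The translates of $\phi$ generate $Y$ over $X$, so the extension is zero dimensional by Corollary \ref{tower}(ii). Finally, $X$ has order $<m$, so $c$ agrees almost everywhere with a function of the vertices other than $\mathbf0$. The same is then true of $\phi(y_{\mathbf0})$. Thus $\phi$ is $Z_{<m}(Y)$-measurable, and $Y$ has order $<m$.
\end{proof}

\section{Proof of Theorem \ref{main}, Part I: zero dimensional extensions}\label{partI}

\begin{defn}[Homogeneous structures]
A \emph{homogeneous structure} on an ergodic $H$-system $X$ is a subgroup $L\leq\mG(X)$ which contains every $T_h$, together with a locally compact group topology on $L$, such that the inclusion is continuous and $X$ is $L$-equivariantly isomorphic to a compact space $L/\Lambda$.

Let $Y\to W$ be an extension, and let $L'$ and $L$ be homogeneous structures on $Y$ and $W$. We say that $(Y,L')$ \emph{lies over} $(W,L)$ if every element of $L'$ induces an element of $L$, the resulting map $L'\to L$ is continuous and onto, and its kernel is totally disconnected and transitive on each fiber of $Y\to W$.
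\end{defn}

The fibers make sense by Lemma \ref{homogeneous}(i). The relation of lying over is transitive. The main result of this section says that a homogeneous structure can be carried through any zero dimensional extension.

\begin{thm}\label{lift}
Let $L$ be a homogeneous structure on $W$, and let $X$ be an ergodic zero dimensional extension of $W$ of order $<k+1$. Then $X$ has an ergodic zero dimensional extension $Y$ of order $<k+1$, with a homogeneous structure $L'$ such that $(Y,L')$ lies over $(W,L)$.
\end{thm}

\subsection{A locally compact subgroup}
Local compactness comes from the following lemma.

\begin{lem}\label{hull}
Let $\mG_\infty=\varprojlim\mG_n$ be an inverse limit of nilpotent Polish groups, and suppose that $Q=\mG_1$ is locally compact. Assume that $\mG_\infty\to Q$ is onto, and that the kernel of each map $\mG_n\to Q$ is a discrete abelian torsion group. Let $C\subseteq\mG_\infty$ be compact and let $S\subseteq\mG_\infty$ be countable. Then there is a subgroup $L'\supseteq C\cup S$ which maps onto $Q$ and carries a locally compact group topology. This topology is finer than that of $\mG_\infty$, and agrees with it on $C$.
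\end{lem}

\begin{proof}
By Proposition \ref{groupfacts}(i), we may enlarge $C$ so that its image is a neighborhood of the identity in $Q$. We also enlarge $S=\{s_1,s_2,\dots\}$ so that its image is dense. Then every subgroup containing $C\cup S$ maps onto $Q$.

The map $\mG_n\to Q$ is open with discrete kernel, so $\mG_n$ is locally compact. Let $O_n\leq\mG_n$ be a compactly generated open subgroup which contains the images of $C$ and of $s_1,\dots,s_n$. The kernel of $O_n\to Q$ is compactly generated, by Proposition \ref{groupfacts}(iii). It is also discrete, abelian and torsion, so it is finite. Therefore $O_n\to Q$ is a proper map. Put
$$L^{(l)}=\{(g_n)_n\in\mG_\infty:\ g_n\in O_n\text{ for all }n\geq l\}.$$
This is a closed subgroup of $\mG_\infty$. By Tychonoff's theorem the map $L^{(l)}\to Q$ is proper, so $L^{(l)}$ is locally compact. Moreover, $L^{(l)}$ is open in $L^{(l+1)}$. Give $L'=\bigcup_lL^{(l)}$ the group topology in which each $L^{(l)}$ is open. It is locally compact and second countable, and we have $C\subseteq L^{(1)}$ and $s_l\in L^{(l)}$.
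\end{proof}

\subsection{Proof of Theorem \ref{lift}}
We use induction on $k$. For $k=0$ all the systems are trivial, so let $k\geq1$.

\textit{Step 1: Coordinates.} Let $Z=Z_{<k}(X)$ and $W_0=Z_{<k}(W)$, and write $X=Z\times_\rho U$. Let $B=A_k(W)$, regarded as a subgroup of $A_k(X)=\widehat U$. By assumption $\widehat U/B$ is torsion. The vertical coordinates of $X$ and $W$ give homomorphic sections $\widehat U\to\mV_k(X)$ and $B\to\mV_k(W)$. On $B$ they differ by a homomorphism into $\mM(Z)$, which extends to $\widehat U$ by divisibility. After changing $\rho$ by a coboundary, we may therefore assume that $W=W_0\times U/B^\perp$ with the natural factor map.

Write $c_\chi=c_{\chi\circ\rho}$ for $\chi\in\widehat U$. This is a $(k+1)$-cube cocycle on $Z$, and it is defined on $W_0$ if $\chi\in B$. By Proposition \ref{HKgroup} and Lemma \ref{typecube}, each $\ell\in L$ has the form $S_{t_0,\psi}$, where $t_0\in\mG(W_0)$, $\psi:W_0\to U/B^\perp$, and
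\begin{equation}\label{given}
d^{[k]}(\chi\circ\psi)=D_{t_0}c_\chi\qquad\text{for all }\chi\in B.
\end{equation}

\textit{Step 2: Extending the base.} Let $L_0$ be the image of $L$ in $\mG(W_0)$, with the quotient topology. It is a homogeneous structure on $W_0$, by Lemma \ref{homogeneous}(i). The induction hypothesis, applied to $Z\to W_0$, gives an extension $V$ of $Z$ and a structure $L_1$ such that $(V,L_1)$ lies over $(W_0,L_0)$.

Put $V_1=V$, and obtain $V_{n+1}$ from $V_n$ by Proposition \ref{kill} with $m=k$. We apply the induction hypothesis a second time, to the extension $\varprojlim V_n\to V$. This gives an extension $V'$ of $\varprojlim V_n$ and a structure $L_2$ such that $(V',L_2)$ lies over $(V,L_1)$. All of these extensions are ergodic, zero dimensional and of order $<k$.

Let $Y=V'\times_\rho U$. By Lemma \ref{basechange}, $Y$ is ergodic and of order $<k+1$, with $Z_{<k}(Y)=V'$. Its last structure group is $U$, so it is a zero dimensional extension of $X$. Choose subgroups $B=B_1\leq B_2\leq\cdots$ with union $\widehat U$, such that every $B_{n+1}/B_n$ is finite and cyclic. Let $Y_n$ be the factor $V'\times U/B_n^\perp$ of $Y$.

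\textit{Step 3: A structure on $Y_1$.} The system $Y_1$ is the fiber product of $V'$ and $W$ over $W_0$. Let
$$Q=\{(t,\ell)\in L_2\times L:\ t\text{ and }\ell\text{ have the same image in }L_0\}.$$
This group is locally compact. If $\ell=S_{t_0,\psi}$, then $(t,\ell)$ acts on $Y_1$ as $S_{t,\psi}$, which belongs to $\mG(Y_1)$ by \eqref{given} and Proposition \ref{HKgroup}. The pair $(V',L_2)$ lies over $(W_0,L_0)$. Hence $Q\to L$ is onto, and its kernel is totally disconnected and transitive on each fiber of $Y_1\to W$. So $Q$ is transitive on the compact space $Y_1$, and $(Y_1,Q)$ lies over $(W,L)$.

\textit{Step 4: Every element of $Q$ lifts to $\mG(Y)$.} Fix $S_{t,\psi}\in Q$. By Proposition \ref{HKgroup} and Pontryagin duality, we need a homomorphism $\chi\mapsto\psi_\chi$ from $\widehat U$ to $\mM(V')$ which equals $\chi\circ\psi$ on $B$ and satisfies
\begin{equation}\label{wanted}
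d^{[k]}\psi_\chi=D_tc_\chi.
\end{equation}
The right hand side is defined on $V$, because $t$ induces an element of $\mG(V)$.

We construct the homomorphism on $B_n$, with values in $\mM(V_n)$, by induction on $n$. The case $n=1$ is \eqref{given}. Write $B_{n+1}=B_n+\Z\chi$, and let $r$ be the order of $\chi$ modulo $B_n$. Choose $\theta\in\mM(V_n)$ with $r\theta=\psi_{r\chi}$. Then $D_tc_\chi-d^{[k]}\theta$ is a $k$-cube cocycle on $V_n$ with values in $C_r$. By the choice of $V_{n+1}$, it equals $d^{[k]}\theta'$ for some $\theta':V_{n+1}\to C_r$. Put $\psi_\chi=\theta+\theta'$. Then \eqref{wanted} holds and $r\psi_\chi=\psi_{r\chi}$, so the homomorphism extends to $B_{n+1}$.

\textit{Step 5: Conclusion.} Let $\mG_n$ be the closed subgroup of $\mG(Y_n)\times Q$ formed by the pairs whose first entry induces the second. Define $\mG_\infty$ in the same way from $Y$. By Proposition \ref{HKgroup}, these are nilpotent Polish groups, $\mG_1=Q$, and $\mG_\infty=\varprojlim\mG_n$. By Step 4, $\mG_\infty\to Q$ is onto. The kernel of $\mG_n\to Q$ consists of the maps $S_{\mathrm{id},\psi}$ in which $\psi$ is a phase polynomial of degree $<k$ with values in the finite group $B^\perp/B_n^\perp$. This is an abelian torsion group, and it is discrete by Lemma \ref{separation}.

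Apply Lemma \ref{hull}, with $C$ the group of vertical rotations by $B^\perp$ and with $S=\{T_h:h\in H\}$. The resulting group $L'$ embeds continuously in $\mG(Y)$ and maps onto $Q$. It contains the compact central subgroup $C$, and the factor of $C$-invariant sets is $Y_1$. By Lemma \ref{homogeneous}(ii), $L'$ is a homogeneous structure on $Y$. The kernel of $L'\to Q$ contains $C$, so it is transitive on the fibers of $Y\to Y_1$. It injects continuously into a product of discrete groups, so it is totally disconnected. Thus $(Y,L')$ lies over $(Y_1,Q)$, and hence over $(W,L)$. \qed

\section{Proof of Theorem \ref{main}, Part II: the toral directions}\label{partII}

The next theorem does not require $H$ to have finite rank.

\begin{thm}\label{fd}
Let $H$ be torsion-free, and let $X$ be a finite dimensional ergodic $H$-system of order $<k+1$. Then $X$ has an ergodic zero dimensional extension $Y$ of order $<k+1$ with a homogeneous structure $L$. Moreover, $Y\cong L/\Lambda$ with $L$ finite dimensional and $\Lambda$ totally disconnected.
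\end{thm}

\begin{proof}
We use induction on $k$, starting from the trivial case $k=0$. Write $X=Z\times_\rho U$ with $Z=Z_{<k}(X)$. Let $V=L_1/\Lambda_1$ be the extension of $Z$ given by the induction hypothesis. By Lemma \ref{basechange}, $X'=V\times_\rho U$ is an ergodic zero dimensional extension of $X$, of order $<k+1$, with $Z_{<k}(X')=V$. Let $\chi_1,\dots,\chi_d$ be a maximal linearly independent subset of $\widehat U$. These characters define a factor $W=V\times\T^d$ of $X'$, and $X'\to W$ is zero dimensional.

Let $L_W$ be the closed subgroup of $\mG(W)\times L_1$ formed by the pairs whose first entry induces the second. By Proposition \ref{HKgroup}, the kernel of $L_W\to L_1$ is $P_{<k}(V)^d$. By Lemma \ref{separation}, this is a Lie group with open subgroup $\T^d$.

Write $d^{[k]}(\chi_i\circ\rho)=\Delta F_i$ on $V^{[k]}$. As $t\to\mathrm{id}$ in $L_1$, the isometries of $L^2(V^{[k]})$ defined by $t^{[k]}$ tend to the identity on product functions, and hence strongly. So the cube cocycles
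$$D_tc_{\chi_i\circ\rho}=F_i\circ t^{[k]}-F_i\qquad(1\le i\le d)$$
tend to zero in measure. By Propositions \ref{rigid} and \ref{HKgroup}, every $t$ near the identity lifts to $\mG(W)$. Thus the image of $L_W$ is open in $L_1$, and $L_W$ is locally compact and finite dimensional by Proposition \ref{groupfacts}.

The image of $L_W$ contains every $T_h$, so it is transitive on $V$ by Lemma \ref{homogeneous}(iii). By Lemma \ref{homogeneous}(ii), applied to the subgroup $\T^d$, the group $L_W$ is a homogeneous structure on $W$. The stabilizer of a point of $W$ maps into a conjugate of $\Lambda_1$. The kernel of this map meets $\T^d$ trivially, so it is discrete. Hence the stabilizer is totally disconnected.

Now apply Theorem \ref{lift} to $X'\to W$. The resulting group maps onto $L_W$ with totally disconnected kernel. So it is finite dimensional, and its stabilizers are totally disconnected.
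\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{approx}, the given system is an inverse limit of finite dimensional factors $X_n$. Regard them as $H$-systems. Let $Y_1$ be the extension of $X_1$ given by Theorem \ref{fd}. Suppose that a finite dimensional ergodic extension $Y_n\to X_n$ of order $<k+1$ has been chosen. A typical ergodic component of $Y_n\times_{X_n}X_{n+1}$ is finite dimensional and of order $<k+1$, by Corollary \ref{tower}(i). Let $Y_{n+1}$ be its extension given by Theorem \ref{fd}.

The factor maps are compatible, so $\varprojlim X_n$ is a factor of $\varprojlim Y_n$. Each $Y_n$ has the form $L_n/\Lambda_n$ with $L_n\leq\mG(Y_n)$, and $L_n$ is $k$-step nilpotent by Proposition \ref{HKgroup}.
\end{proof}

\section{Groups of infinite rank}\label{infinite}

We prove Theorem \ref{counter}. The example is the orbit closure of a polynomial sequence in the Heisenberg nilmanifold. Its restriction to a subgroup $\Z^d$ can be turned into a linear orbit, as in \cite{Le}. We show that this requires more non-central directions as $d$ grows, while a locally compact nilpotent group has only finitely many.

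\subsection{The system}
Choose $e_1,e_2,\ldots\in G$ which form a basis of $G\otimes\Q$, and let $g_i\in\Q$ be the coordinates of $g\in G$. Put
$$\alpha(g)=\sqrt3\,g_1,\qquad\beta(g)=\sqrt2\sum_ig_i^2.$$
Let $N$ be $\R^3$ with the product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+yx')$. Let $\Gamma=\Z^3$ and $M=N/\Gamma$. Let $X\subseteq M^G$ be the orbit closure, under the shift, of the sequence
$$\xi(g)=(\alpha(g),\beta(g),0)\Gamma.$$
We equip $X$ with any ergodic invariant measure $\mu$. The formula $f_0((x,y,z)\Gamma)=e(z-y\lfloor x\rfloor)$ defines a function on $M$, and we put $f(\eta)=f_0(\eta(0))$ for $\eta\in X$.

\begin{lem}
The system $X$ has order $<4$.
\end{lem}

\begin{proof}
The maps $\{0,1\}^4\to N$ whose three coordinates are polynomials of degrees at most $1$, $2$ and $3$ form a group. Multiplying on the right by integer valued elements, we can move the coefficients of the first, second and third coordinates in turn into $[0,1]$. So the image $\mathcal C$ of this group in $M^{16}$ is compact.

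If two elements of $\mathcal C$ agree at $15$ vertices, then their lifts differ by an element which is integral at these vertices. A polynomial of degree at most $3$ has alternating sum zero on $\{0,1\}^4$, so this element is integral at the last vertex too. Thus on $\mathcal C$ each vertex is a continuous function of the others.

The set $\mathcal C$ contains all the cubes $(\xi(g+\omega\cdot\mathbf h))_\omega$ with $g\in G$ and $\mathbf h\in G^4$. By the mean ergodic theorem, $\mu^{[4]}$ is supported on the closure of the set of cubes $(T_{\omega\cdot\mathbf h}\eta)_\omega$. Hence $(\eta_\omega(0))_\omega\in\mathcal C$ for $\mu^{[4]}$-almost every $(\eta_\omega)_\omega$. So the map $\eta\mapsto\eta(0)$ is $Z_{<4}(X)$-measurable, and its translates generate $X$.
\end{proof}

Fix $d\geq1$, and identify the span of $e_1,\dots,e_d$ with $\Z^d$. Let $\mathcal N_d$ be the connected Lie group of maps $n\mapsto(a,b(n),c(n))$ from $\Z^d$ to $N$, where $a$ is a constant and $b,c$ are real polynomials with $\deg b\leq1$ and $\deg c\leq2$. Its Lie bracket is
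\begin{equation}\label{bracket}
[(a,b,c),(a',b',c')]=(0,0,a'b-ab').
\end{equation}
Let $X_d\subseteq M^{\Z^d}$ be the set of sequences
$$n\mapsto(a+\alpha(n),\ b(n)+\beta(n),\ c(n))\Gamma,\qquad(a,b,c)\in\mathcal N_d.$$
As in the lemma, the coefficients can be taken in $[0,1]$, so $X_d$ is compact. It is invariant under the shift, and $\mathcal N_d$ acts on it transitively by left multiplication. Thus $X_d$ is a homogeneous space of the nilpotent Lie group $\mathcal N_d\rtimes\Z^d$. Restriction to $\Z^d$ maps every translate of $\xi$ into $X_d$. It therefore maps $X$ into $X_d$, and $f$ factors through this map.

Write $b(n)=b_0+\sum_ib_in_i$. The coefficients $(a,b_0,\dots,b_d)$ modulo $1$ define a continuous map $X_d\to\T^{d+2}$. The shift by $n$ acts on this torus by
$$a\mapsto a+\sqrt3\,n_1,\qquad b_0\mapsto b_0+\sum_ib_in_i+\beta(n),\qquad b_i\mapsto b_i+2\sqrt2\,n_i.$$
Along any orbit, a nontrivial character is a polynomial in $n$ with an irrational nonconstant coefficient. By Weyl's theorem, every orbit in $\T^{d+2}$ is dense.

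\subsection{Proof of Theorem \ref{counter}}
Let $Y=L/\Lambda$ be a locally compact nilpotent $H$-system, and let $\lambda$ be a joining of $X$ and $Y$. By Proposition \ref{groupfacts}(iv), there are a compactly generated open subgroup $O_0\leq L$ and a compact normal subgroup $K_0$ of $O_0$ such that $O_0/K_0$ is a Lie group. Fix $d>\dim O_0/K_0$, and lift $\Z^d\leq G$ to a subgroup of $H$. Choose a compactly generated open subgroup $O\geq O_0$ which contains the image of $\Z^d$ and is transitive on the compact space $Y$.

Let $K$ be a compact normal subgroup of $O$ such that $O/K$ is a Lie group. There are arbitrarily small such subgroups, and the small ones lie in $K_0$, because $O_0/K_0$ has no small subgroups. It is therefore enough to show that $\int f\otimes F\,d\lambda=0$ when $K\leq K_0$ and $F$ is a continuous function on $K\backslash Y$.

Let $\mathfrak l$ be the Lie algebra of $O/K$. A compact subgroup of a connected nilpotent Lie group is central. So the Lie algebra of $K_0/K$ is central in $\mathfrak l$, and hence
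\begin{equation}\label{center}
\text{the center of }\mathfrak l\text{ has codimension less than }d.
\end{equation}

Project $\lambda$ to $X_d\times(K\backslash Y)$, and let $\lambda'$ be an ergodic component of the image with respect to $\Z^d$. By Theorem \ref{leibman}, $\lambda'$ is invariant under a connected Lie subgroup $J$ of $\mathcal N_d\times O/K$, and its support is a finite union of $J$-orbits. The support maps onto $\T^{d+2}$, since all orbits in this torus are dense. So the map $(a,b)$ from the Lie algebra $\mathfrak j$ of $J$ to $\R^{d+2}$ is onto.

The elements of $\mathfrak j$ with $a=0$ realize all the polynomials $b$, which form a space of dimension $d+1$. By \eqref{center}, one of these elements, $v$ say, has $b\neq0$ and has its $\mathfrak l$-component in the center of $\mathfrak l$. Take $v'\in\mathfrak j$ with $a=1$. By \eqref{bracket},
$$[v,v']=((0,0,b),0)\in\mathfrak j.$$
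Thus $\lambda'$ is invariant under the maps $((0,0,sb),\mathrm{id})$, $s\in\R$, which act on $X_d$ only. Conjugating by the $\Z^d$-action, we see that the same holds with $b(\cdot+e_i)-b$ in place of $b$. Either $b$ or one of these differences is a nonzero constant. Hence $\lambda'$ is invariant under $((0,0,s),\mathrm{id})$ for every $s\in\R$. This map multiplies $f\otimes F$ by $e(s)$, so $\int f\otimes F\,d\lambda'=0$. Integrating over the components completes the proof. \qed

\appendix
\section{Notation and results from Host--Kra theory}\label{background}

The results of \cite{HK} quoted here are stated there for $\Z$. Their proofs apply to every countable abelian group, see \cite[Appendix A]{BTZ} and \cite[Appendix A]{Sh}.

Let $U$ be a compact abelian group. A \emph{cocycle} is a family of measurable maps $\rho_g:X\to U$ with $\rho_{g+h}=\rho_g+\rho_h\circ T_g$. It is a \emph{coboundary} if $\rho_g=\Delta_g\phi$ for some $\phi:X\to U$. It has \emph{type $<m$} if $d^{[m]}\rho$ is a coboundary on $X^{[m]}$. The extension $X\times_\rho U$ carries the product measure and the action $(x,u)\mapsto(T_gx,u+\rho_g(x))$. We topologize cocycles as a subset of $\mM(X)^G$ when $U=\T$.

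\begin{prop}[{\cite[Section 3]{HK}}]\label{cubic}
Let $X$ be a $G$-system.
\begin{enumerate}[(i)]
\item The measure $\mu^{[m]}$ is invariant under the isometries of the cube, and it projects to $\mu^{[l]}$ on each $l$-dimensional face. It is the average of the measures $\lambda^{[m]}$ over the ergodic components $\lambda$ of $\mu$. Factor maps preserve the measures $\mu^{[m]}$ and $\nu^{[m]}$.
\item If $f$ depends only on some of the coordinates of $X^{[m]}$, then $\E(f|\mI^{[m]})$ is its invariant projection in the factor generated by these coordinates. In particular, two distinct vertices are conditionally independent over $\mI^{[0]}$.
\end{enumerate}
\end{prop}

Part (ii), and the statement about factor maps, are consequences of the mean ergodic theorem.

\begin{prop}[{\cite[Sections 4 and 6]{HK}}]\label{factors}
Let $X$ be ergodic and let $k\geq1$.
\begin{enumerate}[(i)]
\item If $W$ is a factor of $X$ and $f\in L^2(W)$, then $\E(f|Z_{<k}(X))=\E(f|Z_{<k}(W))$. In particular, $Z_{<k}(W)=W\cap Z_{<k}(X)$.
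\item The factor $Z_{<1}(X)$ is trivial, and $Z_{<k+1}(X)=Z_{<k}(X)\times_\rho U$ for a compact abelian group $U$ and a cocycle $\rho$ of type $<k$.
\end{enumerate}
\end{prop}

The \emph{Host--Kra group} $\mG(X)$ consists of the invertible measure preserving maps $t$ of $X$ such that, for every $l\geq0$, the diagonal map $t^{[l]}$ preserves $\mu^{[l]}$ and fixes each set of $\mI^{[l]}$. It is a Polish group in the weak topology, and it contains every $T_g$.

\begin{prop}[{\cite[Section 5 and Lemma 10.6]{HK}, \cite[Lemma 6.4]{Sh}}]\label{HKgroup}
Let $X$ be ergodic. The group $\mG(X)$ contains all automorphisms of the system, and each of its elements induces an element of $\mG(Z_{<j}(X))$ for every $j$.

Suppose that $X$ has order $<k+1$, where $k\geq1$. Write $X=Z\times_\rho U$ with $Z=Z_{<k}(X)$ and $d^{[k]}\rho=\Delta F$. Then $\mG(X)$ is $k$-step nilpotent. It consists exactly of the maps
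$$S_{t,\psi}(z,u)=(tz,u+\psi(z)),$$
where $t\in\mG(Z)$, $\psi:Z\to U$ is measurable, and $d^{[k]}\psi=F\circ t^{[k]}-F$.
\end{prop}

\begin{lem}[{\cite[Lemma C.1]{BTZ}}]\label{separation}
For every $m\geq1$ there is $\delta_m>0$ such that, on any ergodic system, every $P\in P_{<m}(X)$ with $\int\|P\|\,d\mu<\delta_m$ is constant. Hence the constants form an open subgroup of $P_{<m}(X)$, of at most countable index.
\end{lem}

\begin{lem}\label{basechange}
Let $X=Z\times_\rho U$ be ergodic of order $<k+1$, with $Z=Z_{<k}(X)$. Let $V$ be an ergodic extension of $Z$ of order $<k$. Then $Y=V\times_\rho U$ is ergodic and of order $<k+1$, and $Z_{<k}(Y)=V$.
\end{lem}

\begin{proof}
Let $Y'$ be a typical ergodic component of $Y=V\times_ZX$. It is generated by $V$ and $X$, so it has order $<k+1$, and $V\subseteq Z_{<k}(Y')$. For bounded functions $f$ on $X$ and $f'$ on $V$, Proposition \ref{factors}(i) gives $\E(ff'|Z_{<k}(Y'))=f'\,\E(f|Z)$. Thus $Z_{<k}(Y')=V$, and $X$ and $V$ are relatively independent over $Z$ in $Y'$. The latter means that $Y'=Y$.
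\end{proof}

\section{Topological groups and homogeneous spaces}\label{groups}

\begin{prop}\label{groupfacts}
The following statements hold.
\begin{enumerate}[(i)]
\item A continuous surjective homomorphism of Polish groups is open \cite[Chapter 1]{BK}. Every compact subset of its target is the image of a compact set \cite[Chapter IX, \S2]{Bou}.
\item If a Polish group has a locally compact closed normal subgroup with locally compact quotient, then it is locally compact \cite[Appendix B]{Sh}.
\item A closed subgroup of a compactly generated, locally compact, nilpotent group is compactly generated \cite[Section 5.A]{CH}.
\item A compactly generated, locally compact, nilpotent group has arbitrarily small compact normal subgroups with Lie quotients \cite{HLM}.
\end{enumerate}
\end{prop}

Consider a continuous homomorphism from a locally compact group $L$ to the group of measure preserving transformations of $X$. We call this action \emph{homogeneous} if it is isomorphic to the action on a compact space $L/\Lambda$.

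\begin{lem}\label{homogeneous}
Let $L$ act on $X$ as above.
\begin{enumerate}[(i)]
\item If the action is homogeneous, then so is its action on any $L$-invariant sub-$\sigma$-algebra. An almost everywhere equivariant map between two homogeneous $L$-spaces agrees almost everywhere with a continuous equivariant map.
\item Let $K\leq L$ be a compact normal subgroup. If the action on the $K$-invariant sets is homogeneous, then the action on $X$ is homogeneous, and $K$ is transitive on the fibers of the factor map.
\item If $X=L/\Lambda$ is compact, then every open subgroup of $L$ which acts ergodically acts transitively.
\end{enumerate}
\end{lem}

\begin{proof}
Every such action has a Borel point realization, and an almost everywhere equivariant map can be made strictly equivariant on an invariant conull set \cite[Appendix B]{Zim}. The image of an orbit under a strictly equivariant map is an orbit with a larger stabilizer. This gives (i).

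For (ii), take a point realization of $X$. The orbit space $K\backslash X$ is a standard Borel $L$-space which realizes the $K$-invariant sets. So it has a conull orbit, with a cocompact stabilizer. The preimage of this orbit is a single conull orbit $L/\Lambda$, and the stabilizer in question is $K\Lambda$. Since $K$ is compact, $\Lambda$ is cocompact.

In (iii), the orbits of the subgroup are open, so they have positive measure. By ergodicity there is only one.
\end{proof}

The last statement follows by applying Leibman's equidistribution theorem to a generic point of the measure.

\begin{thm}[Leibman \cite{Le}]\label{leibman}
Let $\Z^d$ act by translations on a compact homogeneous space of a nilpotent Lie group, not necessarily connected. For every ergodic invariant measure there is a connected closed subgroup $J$ such that the measure is a convex combination of the $J$-invariant probability measures on finitely many closed $J$-orbits.
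\end{thm}

\end{document}
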